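\documentclass{amsart}

\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{prob}{Problem}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Explicit off-diagonal Ramsey graphs]{Explicit Off-Diagonal Ramsey Graphs with a Nearly Linear Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  For every fixed $s\geqslant 4$, we construct explicit graphs which show that the Ramsey number $R(s,t)$ is at least of order $t^{(\lfloor s/2\rfloor-1)/\log_2 s}$.
  This exponent is optimal up to a factor $O(\log s)$, whereas earlier explicit constructions have exponents of order at most $\log s/\log\log s$.
  The proof combines a rank argument in characteristic $2$ with a specific polynomial map that behaves like a generic one.
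\end{abstract}

\maketitle

\section{Introduction}

The \textit{Ramsey number} $R(s,t)$ is the least $N$ such that every $K_s$-free graph $G$ on $N$ vertices has independence number $\alpha(G)\geqslant t$.
For fixed $s\geqslant 3$, the classical bounds of Spencer \cite{Spencer} and of Erd\H{o}s and Szekeres \cite{ES} read
\begin{equation*}
  t^{(s+1)/2-o(1)} \leqslant R(s,t) \leqslant t^{s-1},
\end{equation*}
so the true exponent is linear in $s$.
The lower bound is probabilistic, and it is a long-standing problem to approach it by a construction.
We call a family of graphs \textit{explicit} if the $N$ vertices are bit strings of length $O(\log N)$ and a deterministic algorithm decides adjacency in time polynomial in $\log N$.

Alon \cite{Alon} constructed graphs with exponent $3/2$ for $s=3$; see also \cite{CPR}.
Kostochka, Pudl\'{a}k, and R\"{o}dl \cite{KPR} obtained the exponents $8/5$, $5/3$, and $2$ for $s=4,5,6$.
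For general $s$, Alon and Pudl\'{a}k \cite{AP} reached an exponent of order $\sqrt{\log s/\log\log s}$ in 2001.
The best explicit exponent that we know of has order $\log s/\log\log s$ and is due to Ihringer and Mattheus \cite{IM}.
The constructions for the diagonal case, such as \cite{FW,Li}, do not keep the clique number bounded.

Ihringer and Tanaka \cite{IT}, following Frankl \cite{Frankl}, bounded the independent sets of the orthogonality graph by a matrix of small rank which is invertible modulo $2$ on every independent set.
Here we build graphs around such a matrix, and prove the following:

\begin{thm}
Let $s\geqslant 4$ and $d\geqslant 1$ be integers.
For all sufficiently large $m$, there are explicit graphs on $2^{dm}$ vertices as follows.
\begin{enumerate}
\item[(a)] For each integer $n$ with $1\leqslant n\leqslant s-1$ and $2sd<n(2s-n-1)$, a $K_s$-free graph with independence number at most $(n+1)^m+1$.
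\item[(b)] A graph in which any $h\leqslant s$ vertices span at most $dh$ edges, and whose Shannon capacity, and hence independence number, is at most $(2s-2)^m+1$.
\end{enumerate}
\end{thm}

Given a large $t$, take the largest $m$ with $(n+1)^m+1<t$.
Then $(n+1)^m\geqslant (t-1)/(n+1)$, so (a) gives the exponent $d/\log_2(n+1)$.
For example, $(s,n,d)=(18,14,8)$ gives an exponent above $2.04$, and $(33,25,15)$ gives one above $3.19$.
The choice $n=s-1$, $d=\lfloor s/2\rfloor-1$ is always allowed, and yields:

\begin{cor}
For every $s\geqslant 4$ there is $c_s>0$ such that explicit graphs show
\begin{equation*}
  R(s,t) \geqslant c_s\, t^{(\lfloor s/2\rfloor-1)/\log_2 s}
\end{equation*}
for all sufficiently large $t$.
\end{cor}

In other words, explicit graphs with $\alpha(G)\leqslant N^{\varepsilon}$ can have clique number $O(\varepsilon^{-1}\log\varepsilon^{-1})$.
The earlier constructions give bounds that are more than exponential in $\varepsilon^{-1}$, and order $\varepsilon^{-1}$ is unavoidable.
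Thus the problem is solved up to a logarithmic factor in the exponent, which we are not able to remove.
Part (b) does the same for other dense forbidden subgraphs; for instance, $s=4d+2$ excludes $K_{2d+1,2d+1}$.

Apart from \cite{IM}, the closest earlier work is on nearly orthogonal sets.
Building on \cite{AS,CH}, Haviv, Mattheus, Milojevi\'{c}, and Wigderson \cite{HMMW} proved that there exist $K_s$-free graphs for which a rank bound certifies an exponent of order $s/\log s$.
Their vertex set is a random set of tensors.
One may look for such a set by conditional expectations, but this inspects all $s$-tuples of vertices and gives no fast rule for adjacency.
Our contribution is a formula which takes the place of the random choice.

\section{Proof of the Theorem}

Let $q=2^m$, and let $B$ be a square matrix of rank at most $r$ over $\F_q$, say $B_{xy}=\sum_{a=1}^r f_a(x)g_a(y)$.
Let $X$ be the matrix over $\F_2$ with $X_{xy}=1$ if and only if $B_{xy}=0$.
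Since $q-1=1+2+\dots+2^{m-1}$ and squaring is additive, we have
\begin{equation*}
  X_{xy}=1+B_{xy}^{\,q-1}=1+\prod_{i=0}^{m-1}\sum_{a=1}^{r} f_a(x)^{2^i} g_a(y)^{2^i}.
\end{equation*}
Multiplying out writes $X$ as a sum of $r^m+1$ matrices of rank at most one over $\F_q$.
The rank does not change under field extension, so
\begin{equation}\label{rank}
  \rank X\leqslant r^m+1.
\end{equation}
This is the classical bound on the $2$-rank of point-hyperplane incidences \cite{Smith}, which Blokhuis and Moorhouse \cite{BM} applied to partial ovoids.
It will control the independent sets.

To control the cliques, we build $B$ from a polynomial map.
Fix $s$, $d$, and $n$, and put
\begin{equation*}
  L=2n\binom{d+s-1}{d}, \qquad \Delta=(2s)^{s^2}.
\end{equation*}
Let $K$ be the algebraic closure of $\F_q$.
A polynomial map $K^d\to K^{2n}$ of total degree at most $s-1$ has $L$ coefficients.
List them in a fixed order, and write $w_c$ for the map with coefficient vector $c\in K^L$.
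From now on, let $m\geqslant\Delta^L$.
Choose $\theta$ with $\F_q=\F_2(\theta)$, and define
\begin{equation}\label{map}
  w=w_{c^*}, \qquad c^*=\bigl(\theta,\theta^{\Delta},\theta^{\Delta^2},\dots,\theta^{\Delta^{L-1}}\bigr).
\end{equation}
Note that $w$ maps $\F_q^d$ into $\F_q^{2n}$.
Generic and random polynomials have been used to avoid subgraphs in \cite{BBK,Bukh}.
Replacing generic coefficients by elements of large degree is an idea from algebraic complexity theory; see \cite{HS,KLPS}.

The \textit{degree} of a Zariski closed subset of an affine space over $K$ is the sum of the degrees of its irreducible components.
We need three facts, which can be found in \cite{Heintz}.
\begin{enumerate}
\item[(i)] The common zero set of $k$ polynomials of degree at most $D$, where $D\geqslant 1$, has degree at most $D^k$.
\item[(ii)] If $Z$ is closed and $\pi$ is linear, then the closure of $\pi(Z)$ has degree at most $\deg Z$.
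\item[(iii)] If $Y$ is a proper closed subset, then some nonzero polynomial of degree at most $\deg Y$ vanishes on $Y$.
\end{enumerate}
We also use that the dimension of a constructible set is at most the dimension of its image under a projection plus the largest dimension of a fiber.

\begin{lem}
Let $1\leqslant h\leqslant s$, and let $W\subseteq (K^{2n})^h$ be the common zero set of at most $\binom{s}{2}$ quadratic forms with coefficients in $\F_2$.
If $\codim W>dh$, then there are no pairwise distinct $x_1,\dots,x_h\in K^d$ with $(w(x_1),\dots,w(x_h))\in W$.
\end{lem}

\begin{proof}
Consider the closed set
\begin{equation*}
  Z=\bigl\{(c,x_1,\dots,x_h)\in K^L\times (K^d)^h : (w_c(x_1),\dots,w_c(x_h))\in W\bigr\}.
\end{equation*}
It is defined by at most $\binom{s}{2}$ polynomials over $\F_2$ of degree at most $2s$, so $\deg Z<\Delta$ by (i).
Let $Z_0$ be the open subset of $Z$ on which the $x_i$ are pairwise distinct, and let $Y_0\subseteq K^L$ be its projection to the first factor.
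We have to show that $c^*\notin Y_0$.

Fix pairwise distinct $x_1,\dots,x_h$.
For each $i$, some product of $h-1\leqslant s-1$ affine functions is nonzero at $x_i$ and vanishes at all the other $x_j$.
Hence the linear map $c\mapsto (w_c(x_1),\dots,w_c(x_h))$ is surjective, and the preimage of $W$ has dimension $L-\codim W$.
Letting the $x_i$ vary, we find that
\begin{equation*}
  \dim Z_0\leqslant dh+L-\codim W<L.
\end{equation*}
So the closure $Y$ of $Y_0$ is a proper subset of $K^L$.
The closure of $Z_0$ is a union of irreducible components of $Z$, and therefore $\deg Y\leqslant\deg Z<\Delta$ by (ii).
By (iii), a nonzero polynomial $P$ of degree less than $\Delta$ vanishes on $Y_0$.

We may assume that $P$ has coefficients in $\F_2$.
Indeed, its coefficients lie in some finite field $F$, and after scaling one of them has trace $1$ from $F$ to $\F_2$.
Squaring all coordinates permutes $Y_0$, so every Galois conjugate of $P$ also vanishes on $Y_0$.
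We can thus replace $P$ by its coefficientwise trace, which is nonzero.

All exponents in $P$ are less than $\Delta$.
By uniqueness of expansions in base $\Delta$,
\begin{equation*}
  P\bigl(z,z^{\Delta},\dots,z^{\Delta^{L-1}}\bigr)\in\F_2[z]
\end{equation*}
is a nonzero polynomial of degree less than $\Delta^L\leqslant m$.
Since $\theta$ has degree $m$ over $\F_2$, it is not a root.
Hence $P(c^*)\neq 0$, and $c^*\notin Y_0$.
\end{proof}

We now prove (a).
Write $w=(u,v)$, where $u$ and $v$ take values in $K^n$, and let $\langle\cdot,\cdot\rangle$ be the standard bilinear form on $K^n$.
Identify $\F_q^d$ with $\{0,1\}^{dm}$ by means of the basis $1,\theta,\dots,\theta^{m-1}$, and order it lexicographically.
Put
\begin{equation*}
  B_{xy}=\langle u(x)-u(y),\,v(y)\rangle \qquad (x,y\in\F_q^d),
\end{equation*}
and let $G$ be the graph on $\F_q^d$ in which $x<y$ are adjacent if and only if $B_{xy}=0$.

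The matrix $B$ has zero diagonal.
Its rank is at most $n+1$, because the term $\langle u(y),v(y)\rangle$ depends on $y$ alone.
If $C$ is an independent set of $G$, then the principal submatrix of $X$ on $C$ has ones on the diagonal and zeros above it.
It is therefore invertible, and \eqref{rank} gives
\begin{equation*}
  |C|\leqslant\rank X\leqslant (n+1)^m+1.
\end{equation*}

If $x_1<\dots<x_s$ form a clique of $G$, then $(w(x_1),\dots,w(x_s))$ lies in
\begin{equation*}
  W=\bigl\{(u_1,v_1,\dots,u_s,v_s) : \langle u_i-u_j,v_j\rangle=0 \text{ for all } i<j\bigr\}.
\end{equation*}
By the Lemma, it suffices to show that $\codim W>ds$.
For a point of $W$, let $T_j$ be the span of all differences among $u_1,\dots,u_j$, and let $e_j=\dim T_j$.
Thus $e_1=0$, and the equations of $W$ say that $v_j\in T_j^{\perp}$ for all $j$.
Split $W$ into finitely many constructible pieces according to the sequence $(e_1,\dots,e_s)$.
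Within one piece, choose $u_1,v_1,u_2,v_2,\dots$ in this order.
For each $j\geqslant 2$ there are two cases.
\begin{itemize}
\item If $e_j=e_{j-1}+1$, then $v_j$ is confined to $T_j^\perp$. This lowers the dimension by $e_j$.
\item If $e_j=e_{j-1}$, then $u_j$ is confined to $u_1+T_{j-1}$, and $v_j$ to $T_j^\perp$. This lowers the dimension by $(n-e_j)+e_j=n$.
\end{itemize}
Put $e=e_s$, so that $e\leqslant n\leqslant s-1$.
The first case occurs once for each of the values $e_j=1,\dots,e$.
Hence the codimension of the piece is at least
\begin{equation*}
  \sum_{i=1}^{e} i+(s-1-e)n \geqslant \sum_{i=1}^{n} i+(s-1-n)n=\frac{n(2s-n-1)}{2}>ds.
\end{equation*}
So $G$ is $K_s$-free.

For (b), let $n=s-1$, and equip $K^{2n}$ with the nondegenerate alternating form $\omega((a,b),(a',b'))=\langle a,b'\rangle+\langle a',b\rangle$.
This time put $B_{xy}=\omega(w(x),w(y))$, and join distinct $x,y\in\F_q^d$ if and only if $B_{xy}=0$.
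Then $B$ has rank at most $2s-2$, and $X$ has ones on the diagonal and zeros at all pairs of distinct nonadjacent vertices.
Consequently, $X^{\otimes k}$ restricts to the identity matrix on every independent set in the $k$th strong power of the graph.
As in \cite{Haemers}, the Shannon capacity is at most $\rank X$, which is at most $(2s-2)^m+1$ by \eqref{rank}.

Let $x_1,\dots,x_h$ be distinct vertices, where $h\leqslant s$.
Regard the subgraph that they induce as a graph $H$ on $\{1,\dots,h\}$.
Then $(w(x_1),\dots,w(x_h))$ lies in
\begin{equation*}
  W_H=\bigl\{(z_1,\dots,z_h)\in (K^{2n})^h : \omega(z_i,z_j)=0 \text{ for all } ij\in E(H)\bigr\}.
\end{equation*}
Cover $W_H$ by the pieces on which $(z_i)_{i\in I}$ is a basis of the span of $z_1,\dots,z_h$, one piece for each $I\subseteq\{1,\dots,h\}$.
In such a piece, first choose the $z_i$ with $i\in I$, one at a time.
The vectors already chosen are linearly independent, so each edge inside $I$ lowers the dimension by one.
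Each remaining $z_j$ is confined to a subspace of codimension $2n-|I|\geqslant s-1$, which is at least the degree of $j$ in $H$.
This accounts for all edges, so $\codim W_H\geqslant |E(H)|$.
The Lemma now gives $|E(H)|\leqslant dh$.

Finally, both graphs are explicit.
An irreducible polynomial of degree $m$ over $\F_2$, which serves as the minimal polynomial of $\theta$, can be found deterministically in time polynomial in $m$ \cite{Shoup}.
After that, by \eqref{map}, computing $B_{xy}$ takes a number of operations in $\F_q$ that depends only on $s$, $d$, and $n$.
This completes the proof.

\section{Future Work}

Our construction is meant for fixed $s$.
With the parameters of the Corollary, the threshold $m\geqslant\Delta^L$ is doubly exponential in $s$, and it would be useful to have coefficients that work over much smaller fields.

The factor $\log_2 s$ in the exponent comes from \eqref{rank}.
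That bound is attained by the incidence matrix of all points and hyperplanes \cite{Smith}, so removing the factor requires either more information about the map $w$ or a different bound on independent sets.

\begin{prob}
Find an absolute constant $c>0$ and explicit graphs showing that $R(s,t)\geqslant t^{cs}$ for every fixed $s\geqslant 3$ and all sufficiently large $t$.
\end{prob}

\end{document}
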